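\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand\bits{\{0,1\}}
\newcommand\eps{\varepsilon}
\newcommand\E{\mathbb{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cT{\mathcal{T}}
\newcommand\poly{\mathrm{poly}}
\newcommand\polylog{\mathrm{polylog}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\title{Privately Releasing All Marginals in Time $2^{\tilde O(d^{1/4})}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A marginal query asks how many records of a database $D\in(\bits^d)^n$, as a fraction of $n$, match a given pattern on a given set of columns. We construct an $\eps$-differentially private algorithm with running time $n\cdot2^{\tilde O(d^{1/4})}$ whose output answers every marginal query to within $1/\poly(d)$, provided $n\ge2^{\tilde O(d^{1/4})}/\eps$. To our knowledge, the best previous exponent for worst-case error was $\tilde O(\sqrt d)$, due to Thaler, Ullman, and Vadhan (ICALP '12).

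The same construction learns polynomial-size DNF formulas under arbitrary distributions in time $2^{\tilde O(d^{1/4})}$. We also show that, if local pseudorandom generators with polynomial stretch exist, then all marginals cannot be privately released to error $\alpha$ with running time and database size $\poly(d,1/\alpha)$, whatever form the output takes.
\end{abstract}

\section{Introduction}

Let $D\in(\bits^d)^n$ be a database holding $d$ binary attributes for each of $n$ people. A \emph{marginal query} names some attributes and a value for each, and asks for the fraction of records having all of these values. It is \emph{$k$-way} if it names at most $k$ attributes. We want to publish one summary of $D$ that answers all $3^d$ marginal queries approximately and satisfies \emph{differential privacy}~\cite{DMNS06}. The problem goes back to Barak et al.~\cite{BCDKMT07}.

The difficulty is computational. A database of size $\poly(d)$ is enough if time $2^{O(d)}$ is allowed~\cite{BLR08,HR10}. Hardt, Rothblum, and Servedio~\cite{HRS12} reduced the time to $2^{\tilde O(d^{1/3})}$, on databases of that size, but bounded only the \emph{average} error over a given distribution of queries. For \emph{worst-case} error, Thaler, Ullman, and Vadhan~\cite{TUV12} achieved time and database size $d^{O(\sqrt k)}$ for $k$-way marginals, and hence $2^{\tilde O(\sqrt d)}$ for all marginals. Later work gave other tradeoffs between time, accuracy, and database size~\cite{CTUW14,DNT13}, but we know of no polynomial improvement to this exponent.

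There is an obstacle to such an improvement. The algorithm of~\cite{TUV12} approximates each query by a linear combination of a fixed family of functions of a record. As its authors point out, every such family has size $2^{\Omega(\sqrt d)}$, by a theorem of Klivans and Sherstov~\cite{KS10}. We avoid this bound by choosing the family, privately, to suit the database.

\subsection{Our Results and Techniques}

\begin{theorem}[Releasing Marginals]\label{thm:main}
There is a constant $C$ with the following property. Let $d\ge2$, $\alpha,\beta\in(0,1/2]$, $\eps>0$, and
\[
T=2^{C d^{1/4}\log^{24}(d/\alpha)}.
\]
There is an $\eps$-differentially private sanitizer that runs in time $nT$ on any $D\in(\bits^d)^n$. If $n\ge T\log(1/\beta)/\eps$, then with probability at least $1-\beta$ its output answers all marginal queries on $D$ with error at most $\alpha$. Each answer takes time $T$ to compute.
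\end{theorem}

We have not optimized the power of the logarithm. For $\alpha\ge1/\poly(d)$, the theorem improves on~\cite{TUV12} for $k$-way marginals whenever $k\ge\sqrt d\,\polylog(d)$. Table~\ref{tab} compares the bounds for $k=d$.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Paper & Running Time & Database Size & Error Type\\
\hline
\cite{BLR08,HR10} & $2^{O(d)}$ & $\poly(d)$ & Worst case\\
\cite{CTUW14} & $2^{O(d/\log^{0.99}d)}$ per query & $\poly(d)$ & Worst case, online\\
\cite{HRS12} & $2^{\tilde O(d^{1/3})}$ & $2^{\tilde O(d^{1/3})}$ & Average\\
\cite{TUV12} & $2^{\tilde O(d^{1/2})}$ & $2^{\tilde O(d^{1/2})}$ & Worst case\\
This paper & $2^{\tilde O(d^{1/4})}$ & $2^{\tilde O(d^{1/4})}$ & Worst case\\
\hline
\end{tabular}
\caption{Answering arbitrary marginals with error $\pm.01$. Dependence on the privacy parameters is omitted.}\label{tab}
\end{table}

We view a record as a set $x\subseteq[d]$ and a query as a set $S\subseteq[d]$, and the task is to test whether $x\cap S=\emptyset$. From noisy moments of the database we build a public search tree whose nodes are labelled by sets. At a node labelled $U$, the record covers $x\cap U$ by labels of children. At each of these children, the query covers its own elements in the same way. Roughly, the sum of $\sqrt{|U|}$ over the visited nodes halves after each such pair of moves, so only $\tilde O(\sqrt d)$ nodes are visited. When the query cannot find a small enough cover, it declares an intersection. Our main lemma shows that, for \emph{every} query, this declaration is wrong on few records. A Chebyshev polynomial of degree $\tilde O(d^{1/4})$ detects whether the search reaches a declaration. We then average polynomial coefficients over the records and add noise, as in~\cite{TUV12}.

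Several ideas come from earlier work. Diakonikolas, Kane, and Ren~\cite{DKR25} and Chen, Patel, and Servedio~\cite{CPS26} adapted to the distribution of examples to learn conjunctions agnostically in time $2^{\tilde O(d^{1/3})}$. For \emph{independent} random sets, Babai, Frankl, and Simon~\cite{BFS86} showed that disjointness needs only $\tilde O(\sqrt d)$ bits of communication, and Bottesch, Gavinsky, and Klauck~\cite{BGK15} give the bound $\tilde\Theta(d^{1/4})$ for quantum communication. So our exponent already appears in~\cite{BGK15}. That result concerns known distributions on both inputs, with error averaged over both, and its cost is polynomial in the inverse error. We do not use it: we need an efficient construction from the records alone, valid for every query. Our analysis of moments uses the density-increment and positivity ideas of Kelley and Meka~\cite{KM23,KLM24}. Our polynomial is a linear-algebraic form of the quantum walks of Belovs~\cite{Bel13} and Montanaro~\cite{Mon18}, turned into a low-rank matrix in the spirit of~\cite{BdW01}. All our algorithms are classical.

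Because the dependence on the error is polylogarithmic in the exponent, the construction also improves the bound $2^{\tilde O(d^{1/3})}$ of Klivans and Servedio~\cite{KS04} for learning DNF, along with that of~\cite{DKR25,CPS26} for conjunctions.

\begin{theorem}[Learning]\label{thm:learn}
Under an arbitrary distribution on $\bits^d$, and from random examples alone, conjunctions are agnostically learnable to excess error $\alpha$ in time $2^{d^{1/4}\polylog(d/\alpha)}$, and $m$-term DNF formulas are PAC learnable to error $\alpha$ in time $2^{d^{1/4}\polylog(dm/\alpha)}$.
\end{theorem}

One would most like a sanitizer with time and database size $\poly(d,1/\alpha)$. We rule this out under a standard cryptographic assumption.

\begin{theorem}[Hardness of Releasing Marginals]\label{thm:hard}
Suppose local pseudorandom generators with polynomial stretch exist (Assumption~\ref{ass:prg}). For every integer $C\ge1$ there is a constant $\alpha>0$ such that, for every constant $\eps$ and every $n=n(d)\le d^C$, no sanitizer with running time $\poly(d)$ is both $(\eps,\frac1{20n})$-differentially private and $(\alpha,1/3)$-accurate for all marginals.
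\end{theorem}

\paragraph{On Synthetic Data.}
Our summary is not a synthetic database. Under the stronger assumptions of Ullman and Vadhan~\cite{UV11}, no algorithm this fast can produce one. The earlier hardness results for marginals that we know of restrict either the output, to synthetic data~\cite{UV11}, or the algorithm, to statistical queries~\cite{GHRU11}. Hardness without these restrictions was known for query families that compute cryptographic decryption functions~\cite{DNRRV09,KMUW18}. Theorem~\ref{thm:hard} has neither restriction and applies to marginals.

\section{Preliminaries}

Logarithms are base $2$. We identify sets with their indicator vectors. For vectors and tensors, $\ip\cdot\cdot$ and $\|\cdot\|$ are the Euclidean inner product and norm, and inequalities and absolute values are entrywise. Ties are broken in a fixed order.

\subsection{Differentially Private Sanitizers}

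A \emph{sanitizer} $\mathcal A$ maps a database to a summary, from which an \emph{evaluator} computes answers. Bounds on running time apply to both. We count arithmetic operations and draws from the Laplace distribution at unit cost.

\begin{definition}[Privacy~\cite{DMNS06} and Accuracy]
$\mathcal A$ is \emph{$(\eps,\delta)$-differentially private} if $\Pr[\mathcal A(D)\in O]\le e^\eps\Pr[\mathcal A(D')\in O]+\delta$ for every event $O$ and all $D,D'$ that differ in one row. We omit $\delta$ when it is $0$. It is \emph{$(\alpha,\beta)$-accurate} if, for every $D$, with probability at least $1-\beta$ all answers have error at most $\alpha$.
\end{definition}

\begin{lemma}[Laplace Mechanism~\cite{DMNS06}]\label{lem:lap}
If changing one row changes the vector $f(D)$ by at most $\Delta$ in $\ell_1$ norm, then adding independent Laplace noise of scale $\Delta/\eps$ to its coordinates is $\eps$-differentially private. Privacy parameters add under adaptive composition. Noise of scale $\sigma$ exceeds $\sigma z$ in magnitude with probability $e^{-z}$.
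\end{lemma}

\subsection{Marginals as Disjointness Queries}

For $x,S\subseteq[d]$, let $q_S(x)=1$ if $x\cap S=\emptyset$ and $q_S(x)=0$ otherwise. Each $q_S$ is a marginal. Conversely, replace a record by the set of literals it falsifies, and a marginal by its set of literals. Then every marginal becomes some $q_S$ on $2d$ attributes. So it suffices to treat the queries $q_S$, with $d\ge4$.

\subsection{Approximate Factorizations}

\begin{definition}[Factorization]\label{def:fact}
A \emph{factorization of size $J$} is a pair of maps $\Phi,\Psi$ from subsets of $[d]$ to $[-J,J]^J$ such that $P(x,S)=\ip{\Phi(x)}{\Psi(S)}$ lies in $[0,1]$ for all $x,S$. It is \emph{$\gamma$-accurate} for a distribution $\cD$ on rows if
\[
\E_{x\sim\cD}\,|P(x,S)-q_S(x)|\le\gamma\qquad\text{for every }S\subseteq[d].
\]
\end{definition}

A \emph{statistical query} asks for an estimate of $\E_{x\sim\cD}\,\phi(x)$, where $\phi$ takes values in $[-1,1]$.

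\begin{definition}[Construction]
Let $d\le Q\le J$. A \emph{$(Q,J,\gamma)$-construction} is a deterministic algorithm that makes at most $Q$ adaptive statistical queries and outputs a description of a factorization of size $J$. Running the algorithm, and evaluating a query, $\Phi$, or $\Psi$ at a point, each take time $\poly(J)$. These requirements hold whatever the answers are. If every answer has error at most $1/Q$, the output must be $\gamma$-accurate for $\cD$.
\end{definition}

\section{From Factorizations to Data Release Algorithms}

\begin{theorem}[Releasing a Factorization]\label{thm:release}
A $(Q,J,\alpha/2)$-construction yields a sanitizer for the queries $q_S$ that
\begin{enumerate}
\item is $\eps$-differentially private,
\item runs in time $n\cdot\poly(J)$, with evaluation time $\poly(J)$, and
\item is $(\alpha,\beta)$-accurate if $n\ge8J^4\ln(2J/\beta)/(\alpha\eps)$.
\end{enumerate}
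\end{theorem}

\begin{proof}
Let $\cD$ be the uniform distribution on the rows of $D$.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Sanitizer.} Run the construction, answering each statistical query with its true value plus Laplace noise of scale $4Q/(\eps n)$. Let $(\Phi,\Psi)$ be the result. Let $\widetilde\Phi$ be $\E_\cD\Phi(x)$ plus Laplace noise of scale $4J^2/(\eps n)$ in each coordinate. Output $\widetilde\Phi$ and the description of $\Psi$.

\smallskip
\textbf{Evaluator.} On query $S$, return $\ip{\widetilde\Phi}{\Psi(S)}$.
\end{minipage}}
\end{center}

\emph{Privacy.} Each statistical query has sensitivity $2/n$. Once $\Phi$ is fixed, its mean has $\ell_1$ sensitivity $2J^2/n$. By Lemma~\ref{lem:lap}, each of the two stages is $\eps/2$-differentially private.

\emph{Efficiency.} We evaluate $\Phi$ and at most $Q$ queries on each row.

\emph{Accuracy.} With probability at least $1-\beta$, every noise term has magnitude at most $1/Q$ in the first stage and at most $\alpha/(2J^2)$ in the second. Then, for every $S$, the factorization contributes error at most $\alpha/2$, and so does the second-stage noise.
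\end{proof}

\section{Constructing the Factorization}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:release} and the next theorem, which this section proves.

\begin{theorem}[Factoring Disjointness]\label{thm:fact}
For $d\ge4$ and $\gamma\in(0,1/2]$ there is a $(Q,J,\gamma)$-construction with $Q=2^{\polylog(d/\gamma)}$ and $J=2^{O(d^{1/4}\log^{24}(d/\gamma))}$.
\end{theorem}

We use an even integer $s\ge2$ and a small rational $\nu>0$, both fixed in Section~\ref{sec:tree}, and put
\[
\lambda=\lceil\log d\rceil+1,\qquad K=2\lambda^4,\qquad b=4K^2s,\qquad N_0=(bd^b)^{b\lambda}.
\]
Note that $\sum_{i\le d}1/i\le\lambda$.

Let $M=\E_\cD M(x)$, where $M(x)$ is a tensor indexed by $[d]^p$, $p\le b$, with $\|M(x)\|\le d^b$. With $d^p$ statistical queries of error $\nu/(4d^{2b})$, whose answers we clip to $[-1,1]$ and round, we can estimate each entry to within $\xi=\nu/(2d^b)$. Taking absolute values and adding $\xi$ gives the \emph{upper estimate} $\widehat M$. Its entries are always positive. If the answers have the stated accuracy, which we call being \emph{valid}, then
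\begin{equation}\label{eq:est}
|M|\le\widehat M\qquad\text{and}\qquad\|\widehat M\|\le\|M\|+\nu.
\end{equation}

\subsection{Two Lemmas on Nonnegative Vectors}

A \emph{direction} is a nonnegative rational vector in $\mathbb R^d$ of norm at most $1$. The first lemma extracts directions from a tensor. Similar rounding of nonnegative tensors appears in~\cite{BKS14}.

\begin{lemma}\label{lem:fiber}
From a positive tensor $M$ indexed by $[d]^p$ one can compute, in polynomial time, a set $\cG(M)$ of at most $d^p$ directions such that every vector $y\ge0$ satisfies
\[
\ip M{y^{\otimes p}}\le2\|M\|\max_{g\in\cG(M)}\ip gy^p.
\]
\end{lemma}

\begin{proof}
For a prefix $A\in[d]^i$, let $n_A=(\sum_{B\in[d]^{p-i}}M_{AB}^2)^{1/2}$. For $i<p$, the vector $g_A=(n_{Aj}/n_A)_{j\in[d]}$ is positive and has norm $1$. There are at most $d^p$ such vectors. Let $\eta=\max_A\ip{g_A}y$ and $\Sigma_i=\sum_{A\in[d]^i}n_Ay^A$, where $y^A$ is the product of the entries of $y$ indexed by $A$. Then
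\[
\Sigma_{i+1}=\sum_{A\in[d]^i}n_Ay^A\ip{g_A}y\le\eta\Sigma_i.
\]
Hence $\ip M{y^{\otimes p}}=\Sigma_p\le\eta^p\Sigma_0=\eta^p\|M\|$. Round each entry of each $g_A$ down to a rational, with relative error at most $1/(2p)$. This costs a factor $(1-\frac1{2p})^{-p}\le2$.
\end{proof}

For a direction $g$ and a positive entry $\theta$ of $g$, let $L(g,\theta)=\{j:g_j\ge\theta\}$. Then $\theta\le1$ and $|L(g,\theta)|\le\theta^{-2}$. To \emph{peel} a set $X$ with $g$ means to choose such a $\theta$ maximizing $\theta\,|X\cap L(g,\theta)|$, and to delete $L(g,\theta)$ from $X$.

\begin{lemma}\label{lem:peel}
Suppose a subset of $[d]$ is peeled as long as it is nonempty, each time with a direction $g$ such that $\ip gX\ge|X|/W$ for the current set $X$. Then there are at most $d$ steps, and the chosen thresholds satisfy $\sum1/\theta\le\lambda^2W$.
\end{lemma}

\begin{proof}
Let $a_1\ge a_2\ge\cdots$ be the entries of $g$ on $X$. Then $\ip gX\le\lambda\max_i(ia_i)$. So a step that turns $X$ into $X'$ has $\theta(|X|-|X'|)\ge|X|/(\lambda W)$. Thus it deletes an element, and
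\[
\frac1\theta\le\lambda W\,\frac{|X|-|X'|}{|X|}\le\lambda W\sum_{|X'|<i\le|X|}\frac1i.
\]
Sum over the steps.
\end{proof}

\subsection{Clustering the Rows}

The main lemma assigns each row to a cell whose center correlates with it. If $S$ is disjoint from a noticeable part of a cell, then every subset of $S$ correlates $K$ times better with some direction on a short list than it does with the center.

\begin{lemma}[Clustering]\label{lem:cluster}
Let $U\subseteq[d]$, and let $\omega\in[1,d]$ be rational with $|U|\le\omega^2$. Suppose we are given a map $x\mapsto Y(x)\subseteq U$, and call $x$ \emph{active} if $Y(x)\ne\emptyset$. Using at most $(b+1)N_0$ upper estimates, we can construct at most $N_0$ \emph{cells} $c$, each with a direction $g_c$ and a set $\cH_c$ of at most $d^s$ directions, and a rule assigning each active $x$ to a cell $c(x)$, with the following properties. Say that $S$ \emph{rejects} $c$ if
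\[
\max_{h\in\cH_c}\ip hX<K\ip{g_c}X\qquad\text{for some }X\subseteq S.
\]
\begin{enumerate}
\item Whatever the answers, $\ip{g_{c(x)}}{Y(x)}\ge|Y(x)|/\omega$ for every active $x$.
\item If the answers are valid, then for every $S$,
\[
\Pr_{x\sim\cD}[x\text{ active},\ Y(x)\cap S=\emptyset,\ S\text{ rejects }c(x)]
\le36b\lambda2^{-s}\Pr[x\text{ active}]+38K^sN_0\nu.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The cells form a tree with $b\lambda$ levels. Every active row enters the root, whose direction is the indicator vector of $U$ divided by $\omega$. We process the cells from the top down.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Processing a cell $c$ with direction $g=g_c$.}
Let $E_0$ be the set of rows entering $c$. For $x\in E_0$ put
\[
u(x)=\frac{Y(x)}{\ip g{Y(x)}},\qquad z(x)=u(x)-\frac g{\|g\|^2}.
\]
Write $M_a=\E[\mathbf 1_{E_a}(x)\,u(x)^{\otimes b}]$. For $a=0,\dots,b-1$:
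\begin{enumerate}
\item Obtain $\widehat M_a$. Unless $c$ is on the last level, create a child with direction $h$ for each $h\in\cG(\widehat M_a)$.
\item If $x\in E_a$ has $\ip h{u(x)}^b>2$ for some $h\in\cG(\widehat M_a)$, it enters the child of the first such $h$. The remaining rows form $E_{a+1}$.
\end{enumerate}
Assign the rows of $E_b$ to $c$. Let $Z=\E[\mathbf 1_{E_b}(x)\,z(x)^{\otimes s}]$ and $\cH_c=\cG(\widehat Z)$.
\end{minipage}}
\end{center}

The score $\ip g{Y(x)}$ of a row starts at $|Y(x)|/\omega$, grows by a factor exceeding $2^{1/b}$ with each move, and never exceeds $\sqrt{|Y(x)|}$. So a row makes at most $b\log d\le b\lambda-b$ moves, and never reaches the last level. This proves Part~1. It also gives $\|u(x)\|\le\omega\le d$. Since $\ip g{u(x)}=1$, the vector $z(x)$ is the component of $u(x)$ orthogonal to $g$, so $\|z(x)\|\le d$ too. Thus the upper estimates are available.

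For Part~2, fix a cell and let $\mu=\Pr[E_0]$.

\emph{The rows that stay have a small moment tensor.} We have $0\le M_{a+1}\le M_a\le\widehat M_a$. Lemma~\ref{lem:fiber} gives $\ip{\widehat M_a}{u(x)^{\otimes b}}\le4\|\widehat M_a\|$ for $x\in E_{a+1}$. By \eqref{eq:est},
\[
\|M_{a+1}\|^2\le\ip{\widehat M_a}{M_{a+1}}\le4\mu(\|M_a\|+\nu).
\]
So $\rho_a=(\|M_a\|+\nu)/(\mu+\nu)$ satisfies $\rho_{a+1}\le2\sqrt{\rho_a}+1$, and $\rho_0\le d^b$. By induction, $\rho_a\le9d^{b/2^a}$. As $2^b\ge b^2\ge b\log d$, we get $\|M_b\|\le18(\mu+\nu)$.

\emph{Their central moments are much smaller.} By orthogonality, $\ip{u(x)}{u(x')}=\|g\|^{-2}+\ip{z(x)}{z(x')}$. Raise this to the power $b$, multiply by $\mathbf 1_{E_b}(x)\mathbf 1_{E_b}(x')$, and average over independent $x,x'$:
\[
\|M_b\|^2=\sum_{i=0}^b\binom bi\|g\|^{-2(b-i)}\,\big\|\E[\mathbf 1_{E_b}(x)z(x)^{\otimes i}]\big\|^2
\ge\binom bs\|Z\|^2\ge(2K)^{2s}\|Z\|^2.
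\]
The last step uses $\binom bs\ge(b/s)^s$. Hence $\|\widehat Z\|\le18(2K)^{-s}(\mu+\nu)+\nu$.

\emph{A rejected cell has few rows disjoint from $S$.} Let $X\subseteq S$ witness that $S$ rejects $c$, so $\ip gX>0$. Let $\pi=\Pr[x\in E_b,\ Y(x)\cap S=\emptyset]$. Each row in this event has $\ip{z(x)}X=-\ip gX/\|g\|^2$. Since $s$ is even, Lemma~\ref{lem:fiber} gives
\[
\pi\ip gX^s\le\ip Z{X^{\otimes s}}\le\ip{\widehat Z}{X^{\otimes s}}\le2\|\widehat Z\|K^s\ip gX^s.
\]
Therefore $\pi\le36\cdot2^{-s}\mu+38K^s\nu$. Sum over the rejected cells. Each active row enters at most $b\lambda$ cells, so the values $\mu$ sum to at most $b\lambda\Pr[x\text{ active}]$.
\end{proof}

\subsection{The Search Tree}\label{sec:tree}

We now build a tree $\cT$ whose levels alternate between \emph{row nodes} and \emph{query nodes}. Each node $v$ has a label $U_v\subseteq[d]$, a weight $\omega_v\ge1$ with $|U_v|\le\omega_v^2$, and a set $R_v$ of rows. The root is a row node with label $[d]$ and weight $\omega_0=\lceil\sqrt d\,\rceil$, and its set contains all rows.

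\paragraph{At a row node $v$.} Put $Y_1(x)=x\cap U_v$ for $x\in R_v$, and $Y_1(x)=\emptyset$ for other rows. For $i=1,\dots,d$, do the following.
\begin{enumerate}
\item Apply Lemma~\ref{lem:cluster} to $U_v$, $\omega_v$, and $Y_i$.
\item For each resulting cell $c$ and each positive entry $\theta$ of $g_c$ with $1/\theta\le\lambda^2\omega_v$, create a child $(i,c,\theta)$ with label $L(g_c,\theta)$ and weight $1/\theta$.
\item Each active $x$ peels $Y_i(x)$ with $g_{c(x)}$ to obtain $Y_{i+1}(x)$. If it uses threshold $\theta$, it \emph{selects} the child $(i,c(x),\theta)$. For other rows, $Y_{i+1}(x)=\emptyset$.
\end{enumerate}
For a child $w$, let $R_w$ be the set of rows that select it. By Lemmas~\ref{lem:cluster} and~\ref{lem:peel}, the children selected by $x\in R_v$ have total weight at most $\lambda^2\omega_v$. In particular they exist. Their labels cover $x\cap U_v$.

\paragraph{At a query node $w=(i,c,\theta)$.} For each $h\in\cH_c$ and each positive entry $\theta'$ of $h$ with $1/\theta'\le\lambda^2\omega_w/K$, create a child $(h,\theta')$ with label $L(h,\theta')$, weight $1/\theta'$, and row set $R_w$.

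A query $S$ starts from $X=S\cap U_w$. While $X\ne\emptyset$, it takes the $h\in\cH_c$ maximizing $\ip hX$. If $\ip hX\ge K|X|/\omega_w$, it peels $X$ with $h$. Otherwise it stops, \emph{marks} $w$, and selects no children. If $X$ becomes empty, $S$ \emph{selects} the children $(h,\theta')$ that it used. By Lemma~\ref{lem:peel}, these have total weight at most $\lambda^2\omega_w/K$, so they exist. Their labels cover $S\cap U_w$. Since $g_c\ge1/\omega_w$ on $U_w$, a query that marks $w$ rejects $c$.

\medskip
A row node below the root has weight at most $\lambda^4/K=1/2$ times that of its grandparent. All weights are at least $1$, so $\cT$ has at most $2\lambda$ levels. Its number of nodes is at most
\[
N=2\lambda(d^{s+3}N_0)^\lambda=2^{O(b^2\lambda^3)}.
\]
Choose an even $s=O(\log(d/\gamma))$ with $72d\omega_0b\lambda2^{-s}\le\gamma/4$. This is possible because $b$ is linear in $s$. Then choose $\nu=2^{-\polylog(d/\gamma)}$ with $38dNK^sN_0\nu\le\gamma/4$.

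Let $\cT(x,S)$ be the subtree reached from the root by following the selections of $x$ and $S$. Note that the selections of $x$ do not depend on $S$, and the selections and marks of $S$ do not depend on $x$.

\begin{lemma}\label{lem:tree}
Whatever the answers, the following hold for all $x$ and $S$.
\begin{enumerate}
\item $\cT(x,S)$ has at most $4\lambda^2\omega_0$ nodes.
\item If $x\cap S\ne\emptyset$, then $\cT(x,S)$ contains a marked node.
\end{enumerate}
If the answers are valid, then also, for every $S$,
\begin{enumerate}
\item[3.] $\Pr_{x\sim\cD}[x\cap S=\emptyset\text{ and }\cT(x,S)\text{ contains a marked node}]\le\gamma/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\cT(x,S)$, the total weight of a level of row nodes is at most half that of the previous such level. So the row nodes have total weight at most $2\omega_0$, and the query nodes at most $2\lambda^2\omega_0$. This proves Part~1.

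Let $j\in x\cap S$. The label of the root contains $j$. Every unmarked node of $\cT(x,S)$ whose label contains $j$ has a selected child whose label contains $j$. As the tree is finite, Part~2 follows.

For Part~3, let $V_S$ be the set of row nodes $v$ such that $S$ makes all the query selections on the path to $v$. A node $v\in V_S$ lies in $\cT(x,S)$ exactly when $x\in R_v$. Hence $\sum_{v\in V_S}\Pr[R_v]\le2\omega_0$. The event in Part~3 implies the event of Lemma~\ref{lem:cluster}(2) for one of the $d$ clusterings at some $v\in V_S$. Active rows at $v$ belong to $R_v$, so the probability is at most
\[
d\sum_{v\in V_S}\big(36b\lambda2^{-s}\Pr[R_v]+38K^sN_0\nu\big)\le\gamma/2.\qedhere
\]
\end{proof}

\subsection{Detecting a Marked Node with a Polynomial}

We define two matrices $A_x$ and $B_S$ indexed by the nodes of $\cT$. Let $r=\lceil6\lambda\sqrt{\omega_0}\,\rceil$. Write $e_v$ for the standard basis vectors, and $e$ for that of the root. Let $\psi$ be the vector equal to $r$ at the root and to $1$ elsewhere. The \emph{star} of a node consists of the node and its selected children. The stars of row nodes are pairwise disjoint, as are the stars of query nodes.

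The matrix $A_x$ has one diagonal block for the star of each row node, and is zero elsewhere. This block is the orthogonal projection onto the vectors supported on the star and orthogonal to $\psi$. We define $B_S$ in the same way from the query nodes, except that the $1\times1$ block of a marked node is $1$. Both matrices are rational orthogonal projections. So $H=A_x+B_S$ has its spectrum in $[0,2]$.

Let $t=30r\lambda$, let $T_t$ be the Chebyshev polynomial with $T_t(\cos\varphi)=\cos t\varphi$, and put
\[
F(z)=\frac{1-T_t(1-z)}{t^2z}.
\]
This is a polynomial of degree $t-1$, with $F(0)=1$ and coefficients of magnitude $2^{O(t)}$. On $[0,2]$ we have $0\le zF(z)\le2/t^2$. We also have $F(z)\le1$ there, because $1-\cos t\varphi\le t^2(1-\cos\varphi)$.

\begin{lemma}\label{lem:walk}
The number $p(x,S)=\ip e{F(H)e}$ lies in $[0,1]$. It is at most $0.1$ if $\cT(x,S)$ contains a marked node, and at least $0.9$ otherwise.
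\end{lemma}

\begin{proof}
The first claim holds because $0\le F\le1$ on the spectrum of $H$.

Suppose $\cT(x,S)$ has no marked node, and let $f$ be the restriction of $\psi$ to $\cT(x,S)$. Each star is contained in this subtree or disjoint from it, so $A_xf=B_Sf=0$. As $F(0)=1$ and $F\ge0$,
\[
p(x,S)\ge\frac{\ip ef^2}{\|f\|^2}\ge\frac{r^2}{r^2+4\lambda^2\omega_0}\ge0.9.
\]

Now let $v_0,\dots,v_h$ be a path in $\cT(x,S)$ from the root to a marked node, so $1\le h<2\lambda$. Then
\[
e=(e_{v_0}-re_{v_1})+\sum_{i=1}^{h-1}r(e_{v_i}-e_{v_{i+1}})+re_{v_h}.
\]
The terms lie alternately in the images of $A_x$ and $B_S$, and terms of the same kind have disjoint supports. Thus $e=f_1+f_2$, where $A_xf_1=f_1$, $B_Sf_2=f_2$, and $\|f_1\|^2+\|f_2\|^2=1+2hr^2\le4\lambda r^2$. For $y=F(H)e$, the Cauchy--Schwarz inequality gives
\[
p(x,S)^2=\big(\ip{f_1}{A_xy}+\ip{f_2}{B_Sy}\big)^2\le4\lambda r^2\ip y{Hy}
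\le4\lambda r^2\max_{z\in[0,2]}zF(z)^2\le\frac{8\lambda r^2}{t^2}<0.01.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fact}]
Let $G(z)=\sum_{i>\ell/2}\binom\ell iz^i(1-z)^{\ell-i}$, which maps $[0,1]$ to itself. By Hoeffding's inequality, for some $\ell=O(\log(1/\gamma))$ it is at most $\gamma/2$ on $[0,0.1]$ and at least $1-\gamma/2$ on $[0.9,1]$. Set $P(x,S)=G(p(x,S))$. If the answers are valid, Lemmas~\ref{lem:tree} and~\ref{lem:walk} give $\E_\cD|P(x,S)-q_S(x)|\le\gamma$ for every $S$.

The expression $G(\ip e{F(A_x+B)e})$ is a polynomial of degree at most $t\ell$ in the at most $N^2$ entries of a variable matrix $B$. Let $\Phi(x)$ list its coefficients, and let $\Psi(S)$ list the values of the corresponding monomials at $B=B_S$. Then $P(x,S)=\ip{\Phi(x)}{\Psi(S)}$. The entries of $A_x$ and $B_S$ lie in $[-1,1]$. So the number of monomials, the magnitudes of the coefficients, and the time to compute them by expansion are all $N^{O(t\ell)}$. After padding with zeros, we may take
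\[
\log J=O(t\ell\log N)=O\big(d^{1/4}\lambda^2\cdot\log(1/\gamma)\cdot\lambda^{19}s^2\big)=O\big(d^{1/4}\log^{24}(d/\gamma)\big).
\]
Building $\cT$ uses at most $dN(b+1)N_0d^b$ statistical queries, each with allowed error $\nu/(4d^{2b})$. So $Q=N^{O(1)}=2^{\polylog(d/\gamma)}$ suffices. Sets of rows are never listed. We store the directions, and find the cells and selections of any given $x$ or $S$ by following the rules above, in time $\poly(Q)$. All numbers are rationals of length $\poly(J)$.
\end{proof}

\section{Generalizations and Limitations of Our Approach}

Theorem~\ref{thm:fact} approximates each query on most individual rows, which is more than data release requires. This is what makes it useful for learning. We use regression followed by thresholding, as in~\cite{KKMS08}.

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Encode conjunctions as queries $q_S$. Take $m=1$ in the agnostic case, and let $\gamma=\alpha/(3m)$. Run the construction of Theorem~\ref{thm:fact}, answering each statistical query from $\poly(Q)$ fresh examples. With high probability the result is $\gamma$-accurate for the distribution of unlabelled examples.

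Let the loss of a prediction $z\in\mathbb R$ be $\max(0,1-z)$ on label $1$ and $\max(0,z)$ on label $0$. Let $S_1,\dots,S_m$ be the terms of the target DNF, or let $S_1$ be the best conjunction. The predictor $\sum_iq_{S_i}(x)$ has expected loss $\mathrm{OPT}$, which is $0$ for DNF and the error of $S_1$ in the agnostic case. The loss is $1$-Lipschitz, so $\ip w{\Phi(x)}$ with $w=\sum_i\Psi(S_i)$ has expected loss at most $\mathrm{OPT}+\alpha/3$.

By linear programming, minimize the empirical loss over $w\in[-mJ,mJ]^J$ on $\poly(Jm/\alpha)$ fresh examples. By Hoeffding's inequality and a union bound over a grid, with high probability the minimizer has expected loss at most $\mathrm{OPT}+2\alpha/3$. Comparing a prediction with a uniform threshold in $[0,1]$ errs with probability at most its loss. So the best threshold on one more sample gives error at most $\mathrm{OPT}+\alpha$ with high probability.
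\end{proof}

The exponent $1/4$ in Theorem~\ref{thm:fact} is optimal. The proof adapts the method of Razborov~\cite{Raz03}; compare the quantum lower bound in~\cite{BGK15}.

\begin{proposition}\label{prop:lower}
For every $d$ there is a distribution for which every $\frac1{20}$-accurate factorization has size $2^{\Omega(d^{1/4})}$.
\end{proposition}

\begin{proof}
We may assume $m=\lfloor\sqrt d\rfloor\ge3$. Encode $x\in\mathbb Z_m^m$ as the set $\{(i,x_i):i\in[m]\}$, and let $\cD$ be uniform. Use queries of the same form, and restrict $P$ to these rows and queries. Let $f(z)=\E_xP(x,x+z)$. The Fourier coefficients of $f$ are the diagonal entries of the matrix $P/m^m$ in the orthonormal character basis. This matrix has rank at most $J$ and Frobenius norm at most $1$, so its trace norm is at most $\sqrt J$. Hence $\sum_\xi|\hat f(\xi)|\le\sqrt J$.

Let $g(u)=\sum_\xi\hat f(\xi)u^{|\xi|}$, where $|\xi|$ counts nonzero coordinates, and let $u_0=-1/(m-1)$. For $u\in[u_0,1]$, the value $g(u)$ is the mean of $f(z)$ when each $z_i$ is independently $0$ with probability $(1+(m-1)u)/m$, and otherwise a uniform nonzero element. So $g(u)\in[0,1]$. A random row and query are disjoint with probability $(1-1/m)^m\in[1/4,1/e]$. Now $g(0)$ is the mean of $P$, and $g(u_0)$ is its mean on disjoint pairs. Accuracy therefore gives $g(0)\le0.42$ and $g(u_0)\ge0.8$.

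Truncating $g$ at degree $t=\lceil\log(20\sqrt J)\rceil$ changes it by at most $0.05$ on $[u_0,1/2]$. The truncation is bounded by $1.05$ on this interval, and somewhere its derivative has magnitude at least $0.28(m-1)$. Markov's inequality says that a degree-$t$ polynomial bounded by $M$ on an interval of length $L$ has derivative at most $2t^2M/L$ there. Thus $0.28(m-1)\le4.2t^2$.
\end{proof}

Three gaps remain. Proposition~\ref{prop:lower} uses the requirement $P\in[0,1]$, so it does not exclude faster sanitizers based on unbounded approximations or other methods. We do not improve on~\cite{TUV12} for $k\le\sqrt d$. Finally, the constant $\alpha$ in Theorem~\ref{thm:hard} depends on $C$, so a polynomial-time sanitizer for one fixed error, such as $.01$, is not ruled out.

\appendix
\section{Hardness of Releasing Marginals}

\begin{assumption}[Local Pseudorandom Generators]\label{ass:prg}
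For every integer $c$ there are a constant $\kappa$ and a family of maps $G\colon\bits^m\to\bits^{m^c}$ such that each output bit depends on at most $\kappa$ input bits, and circuits of size $\poly(m)$ distinguish the output on a random seed from uniform only with advantage $m^{-\omega(1)}$.
\end{assumption}

By self-composition, one such generator with output length $m^{1+\Omega(1)}$ suffices. This assumption is used in~\cite{JLS21}, and candidates derive from~\cite{Gol00}. The proof below uses a hybrid argument over users, as in traitor tracing~\cite{DNRRV09,KMUW18}, and a correlation argument similar to the lower bound for stateless mechanisms~\cite{DNV12}. Our encoding of a local generator by conjunctions follows Daniely and Vardi~\cite{DV21}.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $d=m^2$ with $m$ large, so $n\le m^{2C}$. Take the generator $G$ for $c=2C$. Its $i$th output bit $G_i$ applies a predicate $P_i$ to seed positions $I_i(1),\dots,I_i(\kappa)$. Put
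\[
R=4C+2,\qquad V=2^{2^\kappa+R(\kappa+1)},\qquad\alpha=\frac1{10V}.
\]
Suppose the sanitizer exists. We include any coins of the evaluator in the summary.

\emph{The database.} Draw independent seeds $z_{a,l}\in\bits^m$ for $(a,l)\in[R]\times[m]$. User $i$ has a table $u_i\in\bits^{[R]\times[m]}$, specified below and independent of the seeds. The row of user $i$ is the set consisting of
\begin{itemize}
\item an attribute naming the predicate $P_i$,
\item the attributes $(t,I_i(t))$ for $t\in[\kappa]$, and
\item the attributes $(a,l,c_i(a,l))$ for all $a,l$, where $c_i(a,l)=u_i(a,l)\oplus G_i(z_{a,l})$.
\end{itemize}
This needs $2^{2^\kappa}+\kappa m+2Rm\le d$ attributes.

\emph{The queries.} Fix $L=(l_1,\dots,l_R)\in[m]^R$, and call the positions $(a,l_a)$ \emph{open}. The \emph{view} of user $i$ consists of $P_i$ and the bits $\sigma_{a,0}=c_i(a,l_a)$ and $\sigma_{a,t}=z_{a,l_a}(I_i(t))$, for $a\in[R]$ and $t\in[\kappa]$. There are at most $V$ views. The view determines the bit
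\[
b_i(L)=\bigoplus_{a\in[R]}u_i(a,l_a).
\]
Having a given view $(P,\sigma)$ is a query $q_S$. Indeed, let $S$ contain every predicate other than $P$, every $(a,l_a,1-\sigma_{a,0})$, and every $(t,j)$ such that $z_{a,l_a}(j)\ne\sigma_{a,t}$ for some $a$.

Add the evaluator's answers over the views that give bit $1$, clip the sum to $[0,1]$, and call the result $F(L)$. With probability at least $2/3$, it is within $0.1$ of $\frac1n\sum_ib_i(L)$.

Computing $F(L)$ from the database takes polynomial time and uses only the open seeds. We can therefore replace the generator's outputs on the other seeds by uniform strings, one seed at a time, while changing $\E F(L)$ by $m^{-\omega(1)}$. This bound is uniform in $L$ and the tables, since a circuit can hardwire the worst choice. So, up to $m^{-\omega(1)}$, \emph{the mean of $F(L)$ depends on the tables only through their open entries}.

\emph{Some user influences the answers.} A random table \emph{of type} $\tau\in\bits$ has $u(a,l)=w_a$ for all $l$, where $w\in\bits^R$ is uniform subject to $\bigoplus_aw_a=\tau$. Let $\phi_j=\E F(L)$ when $L$ is uniform and the tables are independent, of type $1$ for the first $j$ users and of type $0$ for the rest. Accuracy gives $\phi_0\le0.4$ and $\phi_n\ge0.6$. Fix $j$ with $\phi_j-\phi_{j-1}\ge1/(5n)$.

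Now give the users before $j$ type $1$ and those after $j$ type $0$, and give user $j$ a uniformly random table. Define
\[
\Gamma=m^{-R}\sum_{L\in[m]^R}F(L)\,(2b_j(L)-1)\in[-1,1].
\]
For each $L$, the bit $b_j(L)$ is uniform. Given $b_j(L)=\tau$, the open entries of $u_j$ are distributed as in a table of type $\tau$. Hence
\begin{equation}\label{eq:corr}
\E\,\Gamma\ge\frac{\phi_j-\phi_{j-1}}2-m^{-\omega(1)}\ge\frac1{10n}-m^{-\omega(1)}.
\end{equation}

\emph{Privacy forbids this influence.} Replace row $j$ by the empty set, and write $\E'$ for expectations in this experiment. The function $F$ is now independent of $u_j$. The functions $2b_j(L)-1$ are, up to sign, distinct parity characters of $u_j$, so they are orthonormal. Thus $\E'\Gamma^2\le m^{-R}$. For fixed seeds and tables, $|\Gamma|$ is a $[0,1]$-valued function of the summary. Differential privacy therefore gives
\[
\E|\Gamma|\le e^\eps\,\E'|\Gamma|+\frac1{20n}\le e^\eps m^{-R/2}+\frac1{20n}\le\frac{e^\eps}{mn}+\frac1{20n}.
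\]
For large $m$, this contradicts \eqref{eq:corr}.
\end{proof}

\end{document}
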